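# Soliton resolution for Yang–Mills fields and wave maps on critical wormholes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for all finite-energy spherically symmetric magnetic Yang–Mills fields on the 4+1 dimensional wormhole, and for all finite-energy 2-equivariant wave maps from the 2+1 dimensional wormhole to the sphere. No smallness or parity is assumed. We also construct pure chains of any number of alternating kinks, whose existence was conjectured by Bizoń, Jendrej and Maliborski. Finally, we settle the conjecture of Kowalczyk and Monreal: the instanton orbit is asymptotically stable, but the position of the instanton need not have a limit, finite or infinite.

## 1. Introduction

Let $r=\sinh x\in\mathbb R$ and $\rho=\cosh x=\sqrt{1+r^2}$. We study
$$\rho^2u_{tt}=u_{xx}+f(u),\qquad f=-W',\tag{1.1}$$
with conserved energy $E=\int\big(\tfrac12\rho^2u_t^2+\tfrac12u_x^2+W(u)\big)dx$, in two cases.

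| Model | $W(u)$ | Vacua | Kink $H$ | Kink energy $E_*$ |
|---|---|---|---|---|
| (YM) Yang–Mills in 4+1 dimensions | $\frac12(1-u^2)^2$ | $\pm1$ | $\tanh x$ | $4/3$ |
| (WM) 2-equivariant wave maps in 2+1 dimensions | $2\sin^2u$ | $\pi\mathbb Z$ | $2\arctan e^{2x}$ | $4$ |

In both cases $W''=4$ at the vacua. The linearized equation and its conserved norm are
$$\rho^2\partial_t^2u_L=\partial_x^2u_L-4u_L,\qquad \|(h,k)\|_{\mathcal H}^2=\int(h_x^2+4h^2+\rho^2k^2)\,dx.\tag{1.2}$$

Finite-energy static solutions satisfy $u_x^2=2W(u)$. They are therefore vacua, or kinks joining neighbouring vacua.

A *type* is a sequence of vacua $\ell_0,\dots,\ell_N$ in which consecutive terms are neighbours. It is *alternating* if $\ell_{j+1}=\ell_{j-1}$ for all $j$, which is automatic for (YM). Let $H_j$ be the kink from $\ell_{j-1}$ to $\ell_j$ centred at $0$. The *chain* with positions $\mathbf c\in\mathbb R^N$ and its separation parameter are
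$$H_{\mathbf c}=\ell_0+\sum_{j=1}^N\big(H_j(\cdot-c_j)-\ell_{j-1}\big),\qquad p(\mathbf c)=\sum_{j=1}^{N-1}e^{-(c_{j+1}-c_j)}.$$

### Previous results

Kowalczyk and Monreal [KM] proved local decay for small **odd** perturbations of the (YM) kink. They conjectured that the orbit $\{H(\cdot-c)\}$ is asymptotically stable without oddness, with $c(t)$ either converging or escaping to infinity.

For equivariant wave maps, Bizoń, Jendrej and Maliborski [BJM] list asymptotic orbital stability of the kink as an open problem. From formal and numerical work on (WM), they conjecture that pure alternating $N$-chains exist for all $N\ge2$.

Soliton resolution is known for equivariant wave maps on the 3+1 dimensional wormhole (Rodriguez [R]), where each topological sector has one rigid soliton. It is also known for the flat versions of (YM) and (WM) (Jendrej–Lawrie [JL1]; see also Collot–Duyckaerts–Kenig–Merle [CDKM1]). The flat proofs start from a virial identity with a sign. On the wormhole the throat contributes a term without a sign, and kinks can pass from one end to the other.

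### New results

**Theorem 1 (soliton resolution).** Let $u$ be any finite-energy solution of (YM) or (WM). There exist a type with $N\ge0$, continuous positions $\mathbf c(t)$, and a finite-energy solution $u_L$ of (1.2) such that, as $t\to\infty$,
$$\big\|(u-H_{\mathbf c(t)}-u_L,\ u_t-\partial_tu_L)\big\|_{\mathcal H}\to0,\qquad p(\mathbf c(t))\to0,\qquad \frac{\sinh c_j(t)}t\to0 .$$
Moreover $E=NE_*+\frac12\|(u_L,\partial_tu_L)\|_{\mathcal H}^2$.

In particular, if $u$ joins the same vacua as $H$ and $E<3E_*$, then $N=1$. The dispersion of $u_L$ (Lemma 2.2) then gives, for $v=u-H(\cdot-c(t))$,
$$\|v(t)\|_{L^\infty}+\int_{\mathbb R}(v_r^2+u_t^2)\,dr\to0 .$$
This is asymptotic stability of the orbit. Likewise, solutions in a trivial sector with $E<2E_*$ scatter. Both thresholds are sharp by the next theorem.

For a fixed type, put $\mathbf d(u,k)=\inf_{\mathbf c}\big(\|(u-H_{\mathbf c},k)\|_{\mathcal H}+p(\mathbf c)\big)$.

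**Theorem 2 (inelasticity and existence of chains).** Consider (YM) or (WM).

(a) For every type and $\varepsilon>0$ there is $\eta>0$ with the following property. If a solution has $\mathbf d(u,u_t)\le\eta$ at two times, then $\mathbf d(u,u_t)\le\varepsilon$ at all intermediate times.

(b) Fix an alternating type with $N\ge2$. For every $\mathbf c^*$ with $p(\mathbf c^*)$ small enough, there is a solution with $\|(u(0)-H_{\mathbf c^*},u_t(0))\|_{\mathcal H}\le Cp(\mathbf c^*)$ for which Theorem 1 holds with this type and $u_L=0$. If $c^*_{N+1-j}=-c_j^*$ for all $j$, then $\mathbf c(t)$ can be taken with the same symmetry.

**Theorem 3 (wandering instantons).** Let $\kappa:[1,\infty)\to\mathbb R$ be smooth and bounded, with $(t\partial_t)^j\kappa\in L^2(dt/t)$ for all $j\ge1$. For every $\varepsilon>0$ there is a solution of (YM) such that
$$\|(u(t)-H(\cdot-\kappa(t)),u_t(t))\|_{\mathcal H}\le\varepsilon\quad\text{for all large }t,$$
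and $u(t)-H(\cdot-\kappa(t))\to0$ locally uniformly.

Take $\kappa(t)=A\sin\log\log(t+2)$ and move the time origin to a late zero of $\kappa$. This gives arbitrarily small perturbations of $(H,0)$ for which the instanton crosses the throat infinitely often and its position has limit set $[-A,A]$. So the decay conjectured in [KM] always holds, while the conjectured alternative for $c(t)$ does not hold for all data.

We do not prove the expansion rates predicted in [BJM], and we do not treat wave maps of other equivariance degrees.

### Method

Following the strategy of Duyckaerts, Kenig and Merle [DKM], we classify the solutions that do not radiate. We do this by treating $r$ as the evolution variable, without channel-of-energy inequalities. The resulting Liouville theorem holds on the wormhole. It also holds in flat space with no boundary condition at $r=0$. It therefore applies to every late-time limit of a solution, at every scale.

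## 2. Radiation fields

We use the standard Cauchy theory of one-dimensional semilinear wave equations: global well-posedness in the energy space, finite speed of propagation, and local conservation laws. Solutions are bounded, because $|\int_{u(t,x)}^{u(t,y)}\sqrt{2W}|$ is at most the energy in $[x,y]$.

We also use *sideways uniqueness*, meaning uniqueness with $r$ as the time variable. For example, two solutions that agree for $r>0$ agree everywhere.

In Sections 2 and 3 we allow $\rho=\sqrt{a^2+r^2}$ and $x=\log(r+\rho)$ with $0\le a\le1$, so that $\partial_x=\rho\partial_r$. Equation (1.1) and the energy keep their form. The *wormhole case* is $a=1$, $r\in\mathbb R$. The *flat case* is $a=0$, $r>0$. If $u$ is a wormhole solution, then $u(t_0+\lambda t,\lambda r)$ solves the equation with $a=1/\lambda$ and has the same energy.

Call a distributional solution *admissible* if it is defined for all $t\in\mathbb R$, is bounded and continuous, and has essentially bounded energy. For a constant $\ell$, put $w=\rho^{1/2}(u-\ell)$, $D_\pm=\partial_r\pm\partial_t$ and $\Box=D_+D_-$. Then
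$$\Box w=F:=qw+\rho^{-3/2}W'(u),\qquad q=\frac{2a^2-r^2}{4\rho^4},\qquad |F|\lesssim\rho^{-3/2}.$$
Since $F$ is integrable along rays, there are functions $G_\pm$ with
$$D_\mp w(t,r)=G_\pm(r\mp t)-\int_0^\infty F(t\pm s,r+s)\,ds.\tag{2.1}$$

These *radiation fields* do not depend on $\ell$. Letting $t\to\pm\infty$ gives $\|G_\pm\|_{L^2}^2\le4\sup E$. On the wormhole, the reflection $r\mapsto-r$ gives two more fields for the left end. An admissible solution is *non-radiative* if all its radiation fields vanish. Static solutions are non-radiative.

**Lemma 2.1.** Let $u_n$ be uniformly bounded wormhole solutions with bounded energy. Let $t_n\in\mathbb R$, and let $\lambda_n\equiv1$ or $\lambda_n\to\infty$. A subsequence of $U_n=u_n(t_n+\lambda_nt,\lambda_nr)$ converges locally uniformly to an admissible solution $U$, in the wormhole or the flat case respectively. The ray integrals in (2.1) converge locally uniformly. The fields of $U$ are the weak limits of
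$$\lambda_n^{1/2}G_{n,\pm}(\lambda_n\sigma\mp t_n).\tag{2.2}$$

*Proof.* The energy bound gives local $C^{1/2}$ bounds in $(t,r)$, and (2.2) are the fields of $U_n$. Apply Arzelà–Ascoli, lower semicontinuity of the energy, and dominated convergence in (2.1). ∎

By d'Alembert's formula, if wormhole data converge weakly, the limit is the solution with the limiting data.

**Lemma 2.2.** Given $G\in L^2(\mathbb R)$ for each end, there is a finite-energy solution of (1.2) such that, as $t\to\infty$, we have $\|u_L\|_{L^2(dx)}+\|u_L\|_{L^\infty}\to0$ and
$$\rho^{1/2}D_-u_L-G(r-t)\to0,\qquad\rho^{1/2}D_+u_L\to0\qquad\text{in }L^2(r>0,dr).$$
The same holds at the left end.

*Proof.* By linearity we treat one end. Suppose $G=2g'$ with $g\in C_c^\infty$. Then $\rho^{-1/2}g(r-t)$ solves (1.2) up to a source of size $O(t^{-2})$ in the energy estimate. Duhamel's formula from $t=\infty$ gives $u_L$, with squared norm $\frac12\|G\|_{L^2}^2$. Such $G$ are dense in $L^2$. ∎

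## 3. The Liouville theorem

**Theorem 4.** In both models, and in both the wormhole and the flat case, every non-radiative solution is static.

For flat solutions that are regular at the origin, a rigidity theorem of this kind is in [CDKM1]. Flat exterior asymptotics such as (3.9) below are studied in [CDKM2]. We do not use these results.

### 3.1. Regularity and an integral equation

Let $u$ be non-radiative. Differentiating (2.1) repeatedly shows that $u$ is smooth, with $|\partial_{t,r}^\alpha u|\le C_\alpha r^{-|\alpha|}$ for $r\ge1$ and all $t$. Hence the vacuum $\ell=u(t,\infty)$ is independent of $t$.

Put $z=u-\ell$ and $w=\rho^{1/2}z$. Then
$$F=Vw+\rho^{-3/2}\mathcal N(z),\qquad 0<V=\frac{18a^2+15r^2}{4\rho^4}\le\frac{15}{4r^2},$$
where $\mathcal N(z)=W'(\ell+z)-4z=\frac12W'''(\ell)z^2+O(z^3)$.

Define the cones $\Gamma(t,r)=\{(t',r'):r'\ge r+|t'-t|\}$ and the positive operator $\mathcal Kg(t,r)=\frac12\iint_{\Gamma(t,r)}g$. For $\beta>0$,
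$$\mathcal K(r^{-\beta-2})=\frac{r^{-\beta}}{\beta(\beta+1)}.\tag{3.1}$$

**Lemma 3.1.** Let $g$ be smooth for $r>0$. Suppose that $g,\nabla g\to0$ and $\Box g=O(r^{-5/2})$ as $r\to\infty$ in every cone. Then
$$D_\mp g=-\int_0^\infty\Box g(t\pm s,r+s)\,ds,\qquad g=\mathcal K\Box g .$$
Suppose in addition that $\Box g=\mathcal Vg$ with $\mathcal V$ continuous, and that $r^2\mathcal V\to15/4$ and $g=O(r^{-2})$ in every cone. Then $g=0$.

*Proof.* Integrate along rays, and then in $r$. For the last assertion, note that $|\mathcal V|\le4r^{-2}$ far out in a cone. There (3.1) gives $\sup r^2|g|\le\frac46\sup r^2|g|$, so $g=0$. Gronwall's inequality in $r$ extends this to the whole cone. ∎

### 3.2. Asymptotics at spatial infinity

Let $\mathcal C=\{r\ge1,\ |t|\le r\}$. The energy in $r\ge R+|t|$ is at most the initial energy in $r\ge R$. Together with $|u_t|\lesssim1/r$, this shows that $z\to0$ uniformly as $r\to\infty$ in $\mathcal C$.

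Use the variables $s=\log r$ and $\tau=t/r$, and put
$$Z(s,\tau)=z(t,r),\qquad m(s)=\sup_{s'\ge s,\ |\tau|\le1}e^{-(s'-s)/4}|Z(s',\tau)|,\qquad\omega=m^2+e^{-2s}m .$$
Then $m\to0$. For $s'\ge s$ we have $m(s')\le e^{(s'-s)/4}m(s)$ and $\omega(s')\le e^{(s'-s)/2}\omega(s)$. Induction in (2.1) now gives $|\partial^\alpha z|\le C_\alpha m\,r^{-|\alpha|}$ in $\mathcal C$.

**Step 1: reduction to three modes.** By Lemma 3.1,
$$\partial_t^3w=\mathcal K\big(V\partial_t^3w+\rho^{-3/2}\partial_t^3\mathcal N(z)\big).$$
On $\mathcal C\cap\{r\ge R\}$ the second source term is $O(m(\log R)^2R^{-1/2}r^{-4})$. By (3.1), $\mathcal KV$ has norm at most $15/24$ for the norm $\sup r^2|\cdot|$. We absorb this term, evaluate at $r=R$, and then use the ray formula. The result is
$$r^3|\partial_t^3z|+r^4|\nabla\partial_t^3z|\lesssim m^2\quad\text{in }\mathcal C.\tag{3.2}$$

The equation for $z$ reads
$$r^2z_{tt}=(r\partial_r)^2z-4z-\mathcal N(z)-a^2\rho^{-2}\big(rz_r+f(u)\big).\tag{3.3}$$
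Thus the functions $z_j(s)=r^j\partial_t^jz(0,r)$ satisfy $z_{j+2}=((\partial_s-j)^2-4)z_j+O(\omega)$. By (3.2), $z_3$ and $z_4$ are $O(\omega)$.

If $y$ is bounded and $y'-ky=O(\omega)$ with $k\ge2$, then integration from infinity gives $y=O(\omega)$. Applying this fact three times, we obtain:

- for $j=2$, that $z_2'$ and $z_2''$ are $O(\omega)$;
- for $j=1$, that $z_1'+z_1=O(\omega)$;
- for $j=0$, that $(\partial_s+2)(z_0+z_2/4)=O(\omega)$.

So $Y=(y_0,y_1,y_2)=(z_0+z_2/4,\ z_1,\ z_2/4)$ satisfies
$$y_j'+(2-j)y_j=O(\omega),\qquad j=0,1,2.\tag{3.4}$$
Taylor's formula and (3.2) give
$$Z=y_0+y_1\tau+y_2(2\tau^2-1)+O(m^2),\tag{3.5}$$
with the same bound on the first derivatives of the remainder in $(s,\tau)$.

By (3.4), $|Y(s')|\le|Y(s)|+o(1)e^{(s'-s)/4}m(s)$ for $s'\ge s$, where $o(1)$ refers to $s\to\infty$. Inserting this into (3.5) and the definition of $m$, we get
$$m(s)\lesssim|Y(s)|\quad\text{for large }s.\tag{3.6}$$

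**Step 2: the neutral mode.** Put $\tau=\cos\vartheta$. Then (3.3) becomes
$$\partial_s(Z_s-2\tau Z_\tau)=Z_{\vartheta\vartheta}+4Z+\mathcal N(Z)+O(e^{-2s}m).$$
Define
$$B(s)=-\frac1{2\pi}\int_0^\pi(Z_s-2\tau Z_\tau)\cos2\vartheta\,d\vartheta,\qquad\sigma=|y_0|+|y_1|.$$
By (3.4) and (3.5), $B=y_2+O(\omega)$.

The term $Z_{\vartheta\vartheta}+4Z$ does not contribute to $B'$, since $Z_\vartheta=0$ at $\vartheta=0,\pi$. Also $Z=y_2\cos2\vartheta+O(\sigma+m^2)$, and the leading quadratic term cancels because $\int_0^\pi\cos^32\vartheta\,d\vartheta=0$. Therefore
$$|B'|\lesssim(\sigma+m^2+e^{-2s})\,m.\tag{3.7}$$

Finite energy gives $z_0=y_0-y_2\in L^2(ds)$, and (3.6) gives $m\lesssim\sigma+|z_0|$. By (3.4), for almost every large $s$,
$$\sigma'\le-\sigma+C\omega\le-\tfrac12\sigma+Cz_0^2+Ce^{-2s}.\tag{3.8}$$
Hence $\sigma$ and $m^2$ are integrable.

Write $\bar m(s)$ and $\bar\sigma(s)$ for the suprema over $[s,\infty)$. Integrating (3.7) from infinity gives $y_2=o(\bar m)$, so $\bar m\lesssim\bar\sigma$ by (3.6). The first inequality in (3.8) then gives $\bar\sigma(s+1)\le(e^{-1}+o(1))\bar\sigma(s)$. Thus $m\lesssim e^{-3s/4}$ and $\omega\lesssim e^{-3s/2}$.

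Returning to (3.4) and (3.5), we find $b\in\mathbb R$ such that
$$z=\frac{bt}{r^2}+O(r^{-3/2}),\qquad z_t=\frac b{r^2}+O(r^{-5/2})\tag{3.9}$$
in $\mathcal C$. The argument applies to every time translate of $u$. Since the cones overlap, (3.9) holds in every cone with the same $b$.

**Step 3: the case $b=0$.** The function $v=\rho^{1/2}u_t$ satisfies
$$\Box v=\mathcal Vv,\qquad v=\mathcal K(\mathcal Vv),\qquad\mathcal V=q+\rho^{-2}W''(u).\tag{3.10}$$
If $b=0$, Lemma 3.1 gives $v=0$ for $r>0$. By sideways uniqueness, $u$ is static. It remains to exclude $b\ne0$.

### 3.3. Yang–Mills: a sliding argument

By the symmetries $u\mapsto-u$ and $t\mapsto-t$, assume $\ell=1$ and $b>0$.

We first show that *if $u\ge3/4$ on a cone $\Gamma(T,R)$ with $R\ge1$, then $u_t\ge0$ there.* On such a cone $\mathcal V>0$. By (3.9), $v>0$ in the cone for $r\ge R'$, for some $R'$. Let $n(r)$ be the supremum of the negative part of $v$ on the slice at radius $r$. Then (3.10) gives $n(r)\le C\int_r^{R'}n$, so $n=0$.

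Choose $R\ge1$ with $u\ge7/8$ on $\Gamma(0,R)$. Suppose that $u\ge7/8$ on $\Gamma(T,R)$ for $0\le T\le T_1$. Since $u_t$ is bounded, $u\ge3/4$ on these cones for $0\le T\le T_1+\delta$, with $\delta>0$ independent of $T_1$. So $u_t\ge0$ on them, which restores the bound $u\ge7/8$.

By iteration, $u$ is nondecreasing in $t$ on $\{t\ge0,\ r\ge R\}$. Its limit $u_\infty\ge7/8$ is a finite-energy static solution on $r>R$. Thus $|\partial_xu_\infty|=|1-u_\infty^2|$, and so $u_\infty-1=O(r^{-2})$. On the other hand, monotonicity and (3.9) give
$$u_\infty(r)-1\ge z(r,r)=b/r+O(r^{-3/2}).$$
This is a contradiction.

### 3.4. Wave maps: a parity argument

Assume $\ell=0$ and $b>0$. Now $\mathcal N(z)=O(z^3)$ and $m\lesssim1/r$. Repeating Step 1 with these bounds, the errors in (3.2), (3.4) and (3.5) become $O(r^{-3})$. Hence $u=(b_0+bt)r^{-2}+O(r^{-3})$ in every cone. Translate time so that $b_0=0$.

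Since $f$ is odd, Lemma 3.1 applies to $\rho^{1/2}(u(t,r)+u(-t,r))$. So $u$ is odd in $t$, and
$$u(0,\cdot)\equiv0.\tag{3.11}$$
On the wormhole this holds on all of $\mathbb R$, by sideways uniqueness.

Put $Q=2\arctan(2bte^{-2x})$, which is a static solution for each fixed $t$, and let $h=u-Q$. We claim that
$$|h|+r|\nabla h|\le Cr^{-2}\qquad(t\ge4,\ r\ge1).\tag{3.12}$$

To prove this, fix $T\ge4$ and work in $\{|t-T|\le r,\ r\ge1\}$. There $h=O(r^{-3})$, with a constant depending on $T$. Let $\eta(r)=\min(r^2/T,T/r^2)+1/r$. Uniformly in $T$,
$$|\sin Q|+r^4|Q_{tt}|\lesssim\eta,\qquad\int_1^\infty\eta\,\frac{dr}r\lesssim1 .$$
So $g=\rho^{1/2}h$ satisfies
$$|\Box g|\le\big(\tfrac{15}4+C\eta+C|h|\big)r^{-2}|g|+C\eta\,r^{-7/2}.$$

Insert this into $g=\mathcal K\Box g$, take suprema in $t$, and iterate the term with coefficient $15/4$. The iteration converges by (3.1). Its sum is the Volterra kernel of $\partial_r^2-\frac{15}{4r^2}$, namely
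$$\tfrac14\big(r'^{5/2}r^{-3/2}-r^{5/2}r'^{-3/2}\big)\le r'^{5/2}r^{-3/2},\qquad r'\ge r.$$
Thus $n(r)=r^{3/2}\sup_t|g|$ obeys
$$n(r)\le C\int_r^\infty\big(\eta+\eta n+r'^{-2}n^2\big)\frac{dr'}{r'},\qquad n(\infty)=0 .$$
Gronwall's inequality and continuity give $n\le C$ for $r\ge R_0$, with $C$ and $R_0$ independent of $T$. For $1\le r\le R_0$ we use the boundedness of $h$. The ray formula gives the derivative bound, and (3.12) follows.

We will use the identity
$$\partial_t(\rho^2u_tu_x)=\partial_xP-\frac r\rho\,\rho^2u_t^2,\qquad P=\tfrac12\rho^2u_t^2+\tfrac12u_x^2-W(u).\tag{3.13}$$

*Flat case.* By (3.12), for $t\ge4$ we have $r^2|u_t|\le C$ on $r\ge1$ and $\int_1^\infty|u_r|dr\le C$. The region $r\le1$ is controlled by the energy. So $\int r^2|u_tu_x|\,dx$ is bounded.

Since $P$ is bounded in $L^1(dx)$, integrating (3.13) gives $\int_4^\infty\!\int r^2u_t^2\,dx\,dt<\infty$. But (3.12) shows that $u_t\simeq1/t$ for $r\simeq\sqrt t$, so the inner integral is $\gtrsim1/t$. This is a contradiction.

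*Wormhole case.* By (3.11), the vacuum at the left end is also $0$. The coefficient $b$ of that end is nonzero, by Step 3. So the analogue of (3.12) holds there, up to a sign and a time shift.

Every limit $U$ of translates $u(t_n+\cdot)$ with $t_n\to\infty$ is non-radiative. It satisfies $U=\pi+O(r^{-2})$ at the right end and $U=\pm\pi+O(r^{-2})$ at the left end, uniformly in $t$. Its coefficient $b$ therefore vanishes, so $U$ is static. Kinks join only neighbouring vacua, so $U\equiv\pi$. Consequently $h\to0$ in $C^1_{\rm loc}$ as $t\to\infty$.

Let $\zeta=t\sin Q>0$. It solves $\zeta_{xx}+f'(Q)\zeta=0$, so
$$\partial_x(h_x\zeta-h\zeta_x)=\rho^2Q_{tt}\zeta+\rho^2h_{tt}\zeta+O(h^2\zeta).$$
For $r\ge1$ we have $\zeta+|\zeta_x|\lesssim\min(r^2,t^2/r^2)$ and $|\partial_t^j\zeta|\lesssim t^{-j}\zeta$.

Integrate in $x$ over $r_0\le r\le T$. Then average against $T^{-1}\varphi(t/T)$, where $\varphi\in C_c^\infty(1,2)$ is a probability density. As $T\to\infty$:

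- The boundary terms tend to zero.
- The $h_{tt}$ term is $O(1/T)$, by (3.12) and two integrations by parts in $t$.
- The last term is $O(r_0^{-2})$.
- The $Q_{tt}$ term is at most $-c_0<0$, with $c_0$ independent of $r_0$. Indeed $Q_{tt}<0$ everywhere, and $-\rho^2Q_{tt}\zeta\simeq1$ for $r\simeq\sqrt t$.

For large $r_0$ this is a contradiction. Theorem 4 is proved. ∎

## 4. Proof of Theorem 1

**Lemma 4.1.** Let $(u_n,k_n)$ be states of bounded energy, with $u_n$ uniformly bounded. Suppose that every locally uniform subsequential limit of translates $u_n(x_n+\cdot)$ is a static solution. Then, along a subsequence, there are a type and positions $\mathbf c_n$ such that $p(\mathbf c_n)\to0$ and $h_n=u_n-H_{\mathbf c_n}\to0$ in $L^\infty$. For any such $\mathbf c_n$,
$$E(u_n,k_n)=NE_*+\tfrac12\|(h_n,k_n)\|_{\mathcal H}^2+o(1).\tag{4.1}$$

*Proof.* Among all subsequences, choose a largest family of mutually diverging sequences $c_{j,n}$ such that each $u_n(c_{j,n}+\cdot)$ converges to a centred kink. Each kink uses energy $E_*$, so the family is finite. By maximality, all limits far from these points are vacua. Continuity in $x$ then gives the type and the uniform convergence.

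Since $W$ is quadratic near the vacua, $h_n$ is bounded in $H^1$. Now (4.1) follows by Taylor expansion, because $H_{\mathbf c}''$, $W'(H_{\mathbf c})$ and $W''(H_{\mathbf c})-4$ are bounded in $L^1$. ∎

We also use the elementary fact that two well-separated chains which are close in $L^\infty$ have the same type and nearby positions.

**Step 1: uniform convergence.** Apply Lemma 2.1 to the fixed solution $u$, with $t_n\to\infty$. The functions (2.2) tend weakly to zero, whether $\lambda_n\equiv1$ or $\lambda_n\to\infty$. By Theorem 4, every limit $U$ is static. The same holds at the left end.

So Lemma 4.1 applies along every sequence $t_n\to\infty$. As $u(t)$ is continuous in $L^\infty$, the type is eventually constant. We obtain $\mathbf c(t)$ with
$$p(\mathbf c(t))\to0,\qquad\|h(t)\|_{L^\infty}\to0,\qquad h=u-H_{\mathbf c(t)}.$$
Interpolation on a fine partition makes $\mathbf c$ continuous.

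If $t_n/\lambda_n\to\tau<\infty$, then $U(-\tau,r)=\lim u(0,\lambda_nr)=\ell_N$, so $U$ is constant. Hence $\sinh c_j(t)=o(t)$.

**Step 2: convergence of the derivatives at each scale.** Take $\ell=0$ in (2.1), and rewrite it as
$$u_x\mp\rho u_t-\rho^{1/2}G_\pm(r\mp t)=-\rho^{1/2}\Big(u\,\partial_r\rho^{1/2}+\int_0^\infty F(t\pm s,r+s)\,ds\Big).$$
The right side is scale invariant and passes to the limit in Lemma 2.1. For a static solution $U$ it equals $U_x$. Arguing along arbitrary sequences $(t_n,r_n)$, we conclude that
$$h_x\mp\rho u_t=\rho^{1/2}G_\pm(r\mp t)+o(1)\quad\text{uniformly in }r\ge0.\tag{4.2}$$

Let $u_L$ be given by Lemma 2.2 for the future fields $G_+$ of the two ends. By (4.2), the $\mathcal H$-norm of $(h-u_L,u_t-\partial_tu_L)$ on $x$-intervals of length one tends to zero, uniformly in the interval. Its norm on $|r|\ge2t$ tends to zero by finite speed of propagation. The region $t/2\le|r|\le2t$ has bounded $x$-length. Finally, $u_L$ has vanishing energy in $|r|\le t/2$. It therefore suffices to prove that
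$$n(t):=\int_{|r|\le t/2}(\rho^2u_t^2+h_x^2+4h^2)\,dx\to0 .$$
By (4.1),
$$E=NE_*+\tfrac12\|(u_L,\partial_tu_L)\|^2_{\mathcal H}+\tfrac12n(t)+o(1).\tag{4.3}$$
So $n(t)$ has a limit $n_\infty$.

**Step 3: no energy between the kinks.** Let $\chi$ be a smooth cutoff, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Put
$$A=\int\chi(r/t)\tanh x\;\rho^2u_tu_x\,dx,\qquad B=\int\chi(r/t)\,\rho^2u_tf(u)\,dx,\qquad K=\int_{|r|\le t/2}\rho^2u_t^2\,dx.$$
The multiplier $f(u)$ comes from Jia–Kenig [JK].

By Steps 1 and 2, the energy in $\delta t\le|r|\le t/2$ tends to zero for each $\delta>0$. Hence $A$ and $B$ are $o(t)$, and derivatives of the cutoff contribute $o(1)$ to $A'$ and $B'$.

Static solutions have $P=0$, so Step 2 gives $\int\chi\operatorname{sech}^2x\,(|P|+\rho^2u_t^2)\,dx\to0$. Then (3.13) yields $A'=-K+o(1)$.

From (1.1),
$$B'=\int\chi\big[f'(u)(\rho^2u_t^2-u_x^2)+f(u)^2\big]dx+o(1).$$
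The part over $|x-c_j|\le L$ tends to $-[H_j'f(H_j)]_{-L}^L$, which vanishes as $L\to\infty$. On the remaining intervals, $u$ is uniformly close to a vacuum, where $f'=-4$, and $H_{\mathbf c}$ is close to that vacuum in $H^1$. Letting $t\to\infty$ and then $L\to\infty$, we obtain $B'=-4K+4(n-K)+o(1)$.

Thus $(B-8A)'\to4n_\infty$, while $B-8A=o(t)$. So $n_\infty=0$, and (4.3) gives the energy identity. ∎

## 5. Proof of Theorem 2

### Inelasticity

Let $u_n$ be solutions with $\mathbf d\to0$ at times $a_n\le b_n$, and let $t_n\in[a_n,b_n]$. We show that every limit $U$ in Lemma 2.1 is static. We may assume that $\beta_n=(b_n-t_n)/\lambda_n\to\beta\in[0,\infty]$.

Suppose $\beta=\infty$. Formula (2.1) at time $b_n$ gives $G_{n,+}(r-b_n)=o_{L^2}(1)+O(r^{-1/2})$ for $r>0$. The rescaled field (2.2) is then $o_{L^2}(1)+O((\sigma+\beta_n)^{-1/2})$ for $\sigma>-\beta_n$. So the future fields of $U$ vanish.

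Suppose $\beta<\infty$. The data of $U_n$ at time $\beta_n$ converge locally in energy to static data. In the wormhole case, $U$ is then static. In the flat case, $U$ is static on $r>|t-\beta|$, and we redefine $U(t)=U(\beta)$ for $t\ge\beta$. The result is still admissible on $r>0$, and its future field vanishes.

Treat $a_n$ in the same way. These modifications leave $U(0)$ unchanged and produce a non-radiative solution. By Theorem 4, $U(0)$ is static.

So Lemma 4.1 applies to $u_n(t_n)$ for every choice of $t_n$. By continuity in $t$, the type is the given one throughout $[a_n,b_n]$. Since $E(u_n)\to NE_*$, formula (4.1) gives $\mathbf d\to0$ at time $t_n$. This proves (a).

### Existence

We use the following standard static facts for alternating $\phi^4$ and sine-Gordon chains; see [JL2, §§2 and 4]. They concern only the potential energy, so the weight $\rho$ plays no role.

There are $\varepsilon_0,C>0$ such that each state with $\mathbf d(u,k)<\varepsilon_0$ has a decomposition $u=H_{\mathbf c}+h$ with $h\perp\partial_{c_j}H_{\mathbf c}$ in $L^2(dx)$. The map $u\mapsto\mathbf c(u)$ is $C^1$, its differential is bounded on $L^2$, and $\mathbf c(H_{\mathbf a})=\mathbf a$. Moreover $\|(h,k)\|_{\mathcal H}+p(\mathbf c)\le C\mathbf d(u,k)$, and
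$$C^{-1}\|(h,k)\|_{\mathcal H}^2-Cp(\mathbf c)^2\le E-NE_*\le C\|(h,k)\|_{\mathcal H}^2-C^{-1}p(\mathbf c)^2.\tag{5.1}$$

We follow the topological scheme of [JL2], with part (a) replacing their ejection estimate. Let $u_{\mathbf a}$ be the solution with data $(H_{\mathbf a},0)$. Fix $T>0$. Let $\Omega$ be the relatively open set of $(\mathbf a,t)\in\mathbb R^N\times[0,T]$ such that $p(\mathbf a)<\varepsilon_0$ and $\mathbf d<\varepsilon_0$ along $u_{\mathbf a}$ on $[0,t]$. On $\Omega$ define $\Psi(\mathbf a,t)=\mathbf c(u_{\mathbf a}(t))$.

Suppose $\Psi(\mathbf a,t)=\mathbf c^*$. Applying (5.1) at times $0$ and $t$ gives $E\le NE_*$ and
$$p(\mathbf a)+\|(u_{\mathbf a}(t)-H_{\mathbf c^*},\partial_tu_{\mathbf a}(t))\|_{\mathcal H}\lesssim p(\mathbf c^*).$$
If $p(\mathbf c^*)$ is small, part (a) gives $\mathbf d\le\varepsilon_0/2$ on $[0,t]$. Also $|\dot{\mathbf c}|\le C$, so $|\mathbf a-\mathbf c^*|\le CT$.

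Hence $\Psi^{-1}(\mathbf c^*)$ is compact in $\Omega$. Since $\Psi(\cdot,0)$ is the identity, homotopy invariance of the Brouwer degree gives $\mathbf a$ with $\Psi(\mathbf a,T)=\mathbf c^*$.

Let $u$ be a weak limit of the solutions $u_{\mathbf a}(T-t)$ as $T\to\infty$. It satisfies the required initial bound and has $E\le NE_*$. For all $t\ge0$ it stays within $C\varepsilon_0$ in $H^1$ of a chain of the given type with $p\le C\varepsilon_0$. For $\varepsilon_0$ small, Theorem 1 therefore holds with that type, and the energy identity forces $u_L=0$.

For symmetric $\mathbf c^*$, run the same argument in the subspace $a_{N+1-j}=-a_j$. There $H_{\mathbf a}$ is even if $N$ is even, and odd about $(\ell_0+\ell_1)/2$ if $N$ is odd. The flow preserves both symmetries. ∎

## 6. Proof of Theorem 3

We drive the instanton with a slowly decaying tail. Gustafson, Nakanishi and Tsai [GNT] found this mechanism for the harmonic map heat flow. Pillai [P] constructed oscillating scales for flat corotational wave maps. Prescribing the radiation and solving backwards follows [JLR].

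Write $H_c=\tanh(\cdot-c)$, and $\langle\cdot,\cdot\rangle$ for the $L^2(dx)$ product. Put
$$M(c)=\int\rho^2(H_c')^2dx,\qquad\Theta(c)=\int_0^ce^{-2c'}M(c')\,dc',\qquad\theta=\Theta\circ\kappa .$$
Then $(t\partial_t)^j\theta\in L^2(dt/t)$ for $j\ge1$. Fix a smooth $\psi$ with $\psi=0$ for $r\le1$ and $\psi=1$ for $r\ge2$.

### The radiation

**Lemma 6.1.** For every $\delta>0$ there is a flat (YM) solution $1+z$ on $t\ge0$, with $z=r^2\phi$ and $\|z\|_{L^\infty}+\|(z,z_t)\|_{\mathcal H}\le\delta$, that has the following properties. There is a function $\mu\ge t^{-1/4}$ on $[1,\infty)$, with $\mu\to0$ and $\mu\in L^2(dt/t)$, such that
$$|\partial^\alpha\phi|\lesssim\mu\,t^{-2-|\alpha|}\qquad(r\le t/2,\ |\alpha|\le2).\tag{6.1}$$
With $\gamma(t)=\phi(t,0)$, there is also a function $J$ such that
$$J''=-4\gamma+O(\mu^2t^{-2}),\qquad tJ'\to0,\qquad J-\theta\text{ has a finite limit}.\tag{6.2}$$

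*Proof.* Take data $(z_0,0)$ with $z_0=-\psi(r/R)\,r\theta'(r)$. They are small for large $R$. The function $\phi$ is a radial solution on $\mathbb R^{1+6}$ of
$$\phi_{tt}-\Delta\phi=-6\phi^2-2r^2\phi^3.$$
Use the $L_t^2L^4$ Strichartz estimate and the radial bound $\|r^2\phi\|_{L^\infty}\lesssim\|\nabla\phi\|_{L^2}$. A contraction argument gives a small global solution depending smoothly on the data.

Let $\Phi(s,y)=e^{2s}\phi(e^s,e^sy)$. Its $L_s^2L^4_y$ norm equals the $L^2_tL^4$ norm of $\phi$, and scaling acts on it by translation in $s$. The scaling orbit of our data is smooth in $\dot H^1$. Hence, for every $j$, $\partial_s^j\Phi\in L^2_sL^4_y$ and $|y|^2\partial_s^j\Phi$ is bounded. In particular $\|\partial_s^j\Phi(s)\|_{L^4}\to0$.

The equation for $\Phi$ is
$$\Delta\Phi-(\partial_s-y\cdot\nabla-3)(\partial_s-y\cdot\nabla-2)\Phi=6\Phi^2+2|y|^2\Phi^3 .$$
For fixed $s$ it is elliptic in $|y|<1$, if the $s$-derivatives are treated as sources. Apply interior elliptic estimates to it and to its $s$-derivatives. They improve $L^4$ to $L^6$, then to every $L^p$, and then to $C^2$, using finitely many $s$-derivatives. This proves (6.1) with
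$$\mu(t)=t^{-1/4}+\sum_{j\le j_0}\|\partial_s^j\Phi(\log t)\|_{L^4}$$
for a fixed $j_0$.

By (6.1) for $r\le t/2$ and Cauchy–Schwarz for $r\ge t/2$,
$$\int_0^\infty z^2r^{-3}dr\lesssim\mu^2t^{-2}.\tag{6.3}$$

Define $J(t)=\int_0^\infty(z(t,r)-z_0(r))\,dr/r$. By (6.1) and the energy bound, $J'=O(1/t)$. The equation gives
$$z_{tt}/r=\partial_r(z_r/r+2z/r^2)-(6z^2+2z^3)r^{-3}.$$
With (6.3), this proves the formula for $J''$. Since $J''=o(t^{-2})$, it follows that $tJ'\to0$.

Finally, for $L\ge1$, (6.3) and the energy bound give
$$\Big|\int_0^{Lt}z\,\frac{dr}r\Big|\lesssim L\mu(t),\qquad\Big|\int_{Lt}^\infty(z-z_0)\frac{dr}r\Big|\lesssim\frac1L .$$
Also $\int_t^{Lt}z_0\,dr/r\to0$ for fixed $L$. Thus $J(t)=-\int_0^tz_0\,dr/r+o(1)=\theta(t)+\text{const}+o(1)$. ∎

### The backward construction

On the wormhole put $Z=\psi(r)z$, extended by zero to $r\le0$. For large $T$, let $u^T$ be the solution with data $(H_{\kappa(T)}+Z,Z_t)$ at time $T$. Then $U=u^T-Z$ satisfies
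$$\rho^2U_{tt}=U_{xx}+f(U)-\mathcal F,\qquad\mathcal F=\rho^2Z_{tt}-Z_{xx}-f(U+Z)+f(U).$$
Decompose $U=H_{c(t)}+h$ as in Section 5, and put $d^2=E(U,U_t)-E_*$. By (5.1) with $N=1$, we have $\|(h,U_t)\|_{\mathcal H}\simeq d$ and $|\dot c|\lesssim d$.

We work backwards from $T$ under the bootstrap assumptions
$$d\le1/t,\qquad|c-\kappa|\le1.\tag{6.4}$$
All estimates below are uniform in $T$.

**Energy.** For $r\ge2$, the flat equation gives
$$\rho^2Z_{tt}-Z_{xx}-f(1+Z)=z_r/r+f(1+z)/r^2.$$
Also $|f(1+Z)+f(U)-f(U+Z)|\le C|Z||U-1|$. So $\mathcal F=0$ for $r\le1$, and
$$|\mathcal F|\lesssim|z_r|/r+|z|/r^2+|z||h|\qquad(r\ge1),$$
with an absolute constant in the last term.

By (6.1), $\|Z/\rho\|_{L^\infty}\le2\delta/t$ for large $t$. Hence
$$\|\rho^{-1}\mathcal F\|_{L^2(dx)}\le C\mu t^{-2}+C_0\delta\,d/t,\tag{6.5}$$
with $C_0$ absolute.

We have $(d^2)'=-\langle\mathcal F,U_t\rangle$. For small $\delta$ this gives $|d'|\le C\mu t^{-2}+d/(2t)$. Since $d(T)=0$,
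$$d(t)\lesssim\frac{\nu(t)}t,\qquad\nu(t)=\int_t^\infty(t/s)^{1/2}\mu(s)\frac{ds}s.\tag{6.6}$$
Here $\nu\to0$, and $\nu\in L^2(dt/t)$ by Young's inequality.

**Force.** We claim that
$$\langle\mathcal F,H_c'\rangle=-4\gamma e^{2c}+O(t^{-5/2}).\tag{6.7}$$
By (6.5), the region $r\ge\sqrt t$ contributes $O(t^{-5/2})$. For $1\le r\le\sqrt t$, (6.1) gives
$$\mathcal F=-Z_{xx}-f'(H_c)Z+O(r^4t^{-4}+r^2t^{-2}|h|).$$
The error contributes $O(t^{-5/2})$, since $H_c'\lesssim r^{-2}$. The main term integrates to the value of $-(Z_xH_c'-ZH_c'')$ at $r=\sqrt t$. At that point,
$$Z=\gamma t+O(t^{-3/2}),\qquad Z_x=2\gamma t+O(t^{-3/2}),$$
$$H_c'=e^{2c}t^{-1}+O(t^{-2}),\qquad H_c''=-2e^{2c}t^{-1}+O(t^{-2}).$$
This proves (6.7).

**Momentum.** Put $\Pi=\langle\rho^2U_t,H_c'\rangle=O(d)$. Since $(\partial_x^2+f'(H_c))H_c'=0$, formula (6.7) gives
$$\Pi'=4\gamma e^{2c}+O(d^2+t^{-5/2}).$$
By (6.2) and (6.6),
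$$(e^{-2c}\Pi+J')'=O\big((\mu^2+\nu^2)t^{-2}\big).$$
As $\Pi(T)=0$, integrating twice yields
$$\int_t^T|e^{-2c}\Pi+J'|\le T|J'(T)|+C\int_t^\infty(\mu^2+\nu^2)\frac{ds}s=o(1).\tag{6.8}$$
Here and below $o(1)$ refers to $t\to\infty$, uniformly in $T\ge t$.

**Position.** With $\chi$ as in Section 4, put $I=\langle\rho^2h,\chi(r/t)H_c'\rangle=O(d\sqrt{\log t})$. Using $h_t=U_t+\dot cH_c'$ and (6.4), we find
$$I'=\Pi+M(c)\dot c+O(t^{-3/2}).$$
Therefore
$$\big(\Theta(c)-J-e^{-2c}I\big)'=-(e^{-2c}\Pi+J')+O(t^{-3/2}).$$
Integrate from $t$ to $T$, and use (6.8), (6.2) and $c(T)=\kappa(T)$. This gives $\Theta(c(t))=\theta(t)+o(1)$, and so $c(t)=\kappa(t)+o(1)$.

Together with (6.6), this improves (6.4) on $[T_0,T]$, for some $T_0$ independent of $T$. Let $u$ be a weak limit of $u^T$ as $T\to\infty$. Then
$$\|(u-H_{\kappa(t)}-Z,\ u_t-Z_t)\|_{\mathcal H}\to0 .$$
Finally, $\|(Z,Z_t)\|_{\mathcal H}\le C\delta$ with $C$ absolute, and $Z\to0$ locally uniformly by (6.1). Taking $\delta$ small proves Theorem 3. ∎
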